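\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{remark}
\newtheorem*{question*}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\C}{\mathcal C}
\newcommand{\dC}{\partial\mathcal C}
\newcommand{\bC}{\overline{\mathcal C}}
\newcommand{\HH}{\mathcal H}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Leg}{\mathcal L}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title{Harmonic forms and Euler characteristic in Hilbert geometries}
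\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study square-integrable harmonic forms on Hilbert geometries of dimension $2m$, with values in the $m$-th exterior power of the underlying vector space. We show that such forms exist as soon as the boundary contains two linked $(m-1)$-cycles which are not joined by a short chain of segments. We deduce that every closed strictly convex projective manifold of dimension $2m$ satisfies the strict Hopf inequality $(-1)^m\chi>0$. The same holds without strict convexity when the fundamental group is relatively hyperbolic.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Hyperbolic space is the Hilbert geometry of an ellipsoid, and one would like to know which of its analytic features survive for other convex sets. For the Laplacian on functions, this was studied by Barthelm\'e, Colbois, Crampon and Verovic \cite{BCCV}. They showed that regular Hilbert geometries have the hyperbolic bottom of essential spectrum, but may have arbitrarily small eigenvalues. Their regularity assumption excludes all the convex sets with a compact quotient, except the ellipsoid \cite{Benzecri}.

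This article deals with differential forms, and makes no regularity assumption. The hyperbolic space of dimension $2m$ carries $L^2$ harmonic forms in degree $m$ and in no other degree \cite{Dodziuk}. By Atiyah's index theorem, its compact quotients therefore satisfy $(-1)^m\chi>0$. Hopf's conjecture predicts this inequality for all closed Riemannian manifolds of negative curvature, and Gromov proved it in the K\"ahler case \cite{Gromov}. We will see that, with suitable coefficients, strictly convex Hilbert geometries inherit both the harmonic forms and the inequality.

\subsection{Hilbert geometries and twisted forms}

Throughout, $n=2m\geqslant 2$, $N=n+1$ and $V=\R^N$. Let $\C\subset\RP^n=\mathbb P(V)$ be a properly convex open set, that is, a bounded convex open subset of an affine chart. Its Hilbert metric is given by the Finsler norm
\[
F_\C(y,w)=\frac12\Big(\frac1{s_+}+\frac1{s_-}\Big),\qquad\text{where } s_\pm>0 \text{ and } y\pm s_\pm w\in\dC .
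\]
A \emph{segment} will always mean a closed segment of positive length contained in $\dC$. The set $\C$ is \emph{strictly convex} if there is none. A \emph{closed convex projective manifold} is a compact quotient $M=\C/\Gamma$ by a discrete torsion-free group of projective automorphisms.

The affine sphere of $\C$ provides a Riemannian metric on $\C$ which is bi-Lipschitz to $F_\C$. It also provides a fibre metric on the trivial flat bundle with fibre
\[
E=\Lambda^mV
\]
(see Section \ref{sec_barriers}). We denote by $\HH(\C)$ the space of square-integrable $E$-valued $m$-forms $\alpha$ on $\C$ with $d\alpha=d^*\alpha=0$.

\subsection{Main results}

\begin{thmintro}\label{thm_euler}
Let $M=\C/\Gamma$ be a closed convex projective manifold of dimension $2m$. Suppose that $\C$ is strictly convex or, more generally, that $\Gamma$ is hyperbolic relative to a finite family of proper subgroups. Then
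\[
(-1)^m\chi(M)>0 .
\]
\end{thmintro}

Here are some comments on this statement.
\begin{itemize}
\item By Benoist \cite{Benoist04}, $\C$ is strictly convex exactly when $\Gamma$ is Gromov-hyperbolic. So the first case is the analogue of Hopf's conjecture for Hilbert metrics. These manifolds need not admit a hyperbolic metric \cite{Kapovich}.
\item Bucher, Francaviglia and Rago ask in \cite[Question 1.3]{BFR} whether $\chi(M)\neq0$ whenever $\C$ is indecomposable and not symmetric. Theorem \ref{thm_euler} gives a positive answer for all relatively hyperbolic groups. This class contains the non-strictly convex examples listed in \cite{BFR}, such as those of \cite{BV}.
\item The companion question, on the positivity of the simplicial volume, was answered by Tamburelli \cite{Tam2}. This does not imply $\chi\neq0$, as the symmetric sets of higher rank show.
\item It follows that $M$ has no nowhere vanishing vector field, and that no finite cover of $M$ fibres over the circle.
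\end{itemize}

Theorem \ref{thm_euler} comes from a result on arbitrary Hilbert geometries, in which no group is involved. The boundary $\dC$ is a sphere of dimension $2m-1$, so two disjoint reduced $(m-1)$-cycles in it have a linking number. Homology is singular homology with real coefficients.

\begin{thmintro}\label{thm_linking}
Let $Y,Y'$ be disjoint compact subsets of $\dC$ which cannot be joined by a chain of at most four segments. Let $k$ be the rank of the linking pairing between $\widetilde H_{m-1}(Y)$ and $\widetilde H_{m-1}(Y')$. Then
\[
\dim\HH(\C)\geqslant\frac k2\binom{2m+1}{m}.
\]
\end{thmintro}

Some assumption on the segments is needed: a simplex covers a torus, so it has $\HH(\C)=0$ by formula \eqref{eq_atiyah} below.

\begin{corintro}\label{cor_harmonic}
\begin{enumerate}
\item If $\C$ is strictly convex, or if $\dC$ is $C^1$, then $\HH(\C)$ is infinite-dimensional. This applies to every regular Hilbert geometry of dimension $2m$.
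\item Let $Y\subset\dC$ be a compact set which meets no segment. If $\widetilde H_j(\dC\sm Y)\neq0$ for some $0\leqslant j\leqslant m-1$, then $\HH(\C)\neq0$. This applies when $Y$ separates $\dC$, or is a topological $(m-1)$-sphere.
\end{enumerate}
\end{corintro}

For hyperbolic manifolds, the Euler characteristic is proportional to the volume. Our last result is a substitute for this formula.

\begin{thmintro}\label{thm_volume}
For all $m$ and $\delta$, there is $c>0$ such that $(-1)^m\chi(M)\geqslant c\,\vol(M)$ for every closed convex projective manifold $M=\C/\Gamma$ of dimension $2m$ whose Hilbert geometry $\C$ is $\delta$-hyperbolic.
\end{thmintro}

Here $\vol$ may be the Holmes--Thompson, Busemann or Blaschke volume, since their ratios are bounded in terms of $n$.

As in \cite{Gromov}, the argument has a vanishing half and an existence half. The vanishing half is a variant of the Kodaira--Nakano theorems for Hessian manifolds of Shima \cite{Shima} and Akagawa \cite{Akagawa}, and by itself it only yields the weak inequality. Cohomology with flat coefficients has already been applied to the Euler characteristic of convex projective $4$-manifolds by Tamburelli \cite{Tam1}. We have not compared the four-dimensional statements in detail, and claim no priority where they overlap.

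The contribution of this article is the existence half. Instead of Gromov's perturbation by a line bundle, it uses convex weights in the manner of \cite{AV,Hormander}, on both $\C$ and its dual. The idea of looking for linked cycles comes from the work of Adiprasito, Nevo and Samper \cite{ANS}, who bound the $g$-numbers of a simplicial polytope from below by the homology of induced subcomplexes.

We do not settle the question of \cite{BFR} in full. By Theorem \ref{thm_euler}, what is left of it is the following.

\begin{question*}
Is $\chi(M)\neq0$ when $\C$ is indecomposable and not symmetric, but $\Gamma$ is not relatively hyperbolic?
\end{question*}

\subsection*{Structure of this paper}
Section \ref{sec_prelim} collects what we need on $L^2$-complexes, affine spheres and the Legendre transform.\\
In Section \ref{sec_gap}, we obtain a spectral gap outside the middle degree, for a range of weights.\\
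In Section \ref{sec_infinity}, we construct closed forms and primitives with a controlled behavior at infinity.\\
Theorem \ref{thm_linking} and Corollary \ref{cor_harmonic} are proved in Section \ref{sec_middle}, and Theorems \ref{thm_euler} and \ref{thm_volume} in Section \ref{sec_euler}.

\section{Preliminaries}\label{sec_prelim}

We write $a\asymp b$ when the ratio $a/b$ stays between two positive constants.

\subsection{$L^2$-complexes}

Consider a complete Riemannian manifold with a smooth positive measure, and a flat bundle with a smooth fibre metric. The square-integrable forms with values in this bundle form a complex, where $d$ is taken in the sense of distributions, with its maximal domain. Set
\[
\Q(\alpha)=\|d\alpha\|^2+\|d^*\alpha\|^2 .
\]
By completeness, $d+d^*$ is essentially self-adjoint on compactly supported smooth forms \cite{Chernoff}. So these forms are dense in the domain of $\Q$ for the graph norm.

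\begin{defin}
The complex has \emph{gap $\lambda$ in degree $q$} if $\Q(\alpha)\geqslant\lambda\|\alpha\|^2$ for all compactly supported smooth $q$-forms. It is \emph{concentrated} if it has a positive gap in every degree $q\neq m$.
\end{defin}

There is a positive gap in degree $q$ if and only if the complex is exact in degree $q$ and $d$ has closed range on $q$-forms \cite[Section 1.1]{Hormander}. Hence being concentrated is not affected by passing to equivalent norms. In a concentrated complex all the ranges are closed, so the cohomology $H^m$ is isomorphic to the space of harmonic $m$-forms.

\begin{lem}\label{lem_weights}
Let $\theta$ be a smooth function with $|d\theta|\leqslant A$. For $a\in\R$, consider the complex obtained by multiplying the measure by $e^{2a\theta}$.
\begin{enumerate}
\item If the original complex has gap $\lambda$ in degree $q$ and $|a|A<\sqrt\lambda$, the new one has a positive gap in degree $q$.
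\item If the new complex is concentrated for all $a$ in an interval, then $\dim H^m\in\mathbb N\cup\{\infty\}$ is constant on this interval.
\end{enumerate}
\end{lem}

\begin{proof}
Multiplication by $e^{a\theta}$ is an isometry from the weighted space to the original one. It turns the weighted operator $d+d^*$ into
\[
T_a=d+d^*-a\,(d\theta\wedge{}+\iota_{\nabla\theta}).
\]
The operator in parentheses has norm at most $A$, which gives (1). For (2), consider $T_a$ as an operator from the forms of degree $\not\equiv m$ to those of degree $\equiv m$ modulo $2$. It is injective with closed range, and its cokernel is the space of harmonic $m$-forms. The index of a semi-Fredholm operator, finite or not, is invariant under small bounded perturbations \cite[Chapter IV, \S5]{Kato}.
\end{proof}

\subsection{Barriers and the Blaschke metric}\label{sec_barriers}

Let $X\subset V$ be an open convex cone over $\C$. We identify $\C$ with a bounded hyperplane section of $X$, and this hyperplane with $\R^n$. Points of $X$ are written $x=e^ry$ with $y\in\C$, and Lebesgue measure is $dx=e^{Nr}dr\,dy$. Functions on $X$ which are homogeneous of degree one are identified with their restrictions to $\C$. The symbol $\Hess$ denotes the Hessian in linear coordinates.

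\begin{defin}
A \emph{barrier} is a smooth positive function $v$ on $X$, homogeneous of degree one, such that $G_v=\Hess(-\log v)$ is a complete Riemannian metric.
\end{defin}

Put $t=\log v$. Dilations preserve $G_v$, and homogeneity gives $G_v(x,\cdot)=dt$. So, on $X=\C\times\R$,
\begin{equation}\label{eq_product}
G_v=g_v+dt^2,\qquad |e|_{G_v}=e^{-pt}|e|_v\quad(e\in\Lambda^pV),\qquad dx=e^{Nt}\,dt\,d\mu_v .
\end{equation}
Here $g_v$ is a complete metric on $\C$, $|\cdot|_v$ is a fibre metric on $\C\times\Lambda^pV$, and $\mu_v=v^{-N}dy$. These data define the \emph{complex of $v$} with values in $\Lambda^pV$. Since $-\Hess v=v\,(G_v-dt^2)$, barriers are concave.

We use the following known facts.

\begin{thm}[Cheng--Yau \cite{CY}, see \cite{Loftin}; Benoist--Hulin {\cite[Section 3]{BH}}]\label{thm_CY}
There is a unique barrier $u=u_\C$ with $\det G_u=u^{-2N}$ which extends continuously by $0$ to $\partial X$. It depends continuously on $\C$, together with its derivatives, uniformly on compact sets. There is a constant $c_n$ such that $c_n^{-1}F_\C\leqslant\sqrt{g_u}\leqslant c_nF_\C$.
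\end{thm}

The hypersurface $\{u=1\}$ is the affine sphere, $g=g_u$ is the Blaschke metric, and $\mu=\mu_u$ is its Riemannian volume. Unless otherwise stated, norms on $\C$ are those given by $u$. In particular, this defines $\HH(\C)$.

\begin{lem}\label{lem_gradient}
The restriction to $\C$ of a smooth function on $\R^n$ has bounded $g$-gradient. So does $\log h$, if $h$ is smooth, positive and concave on $\C$.
\end{lem}

\begin{proof}
As $\C$ is bounded, the Euclidean norm is at most a multiple of $F_\C$. Concavity gives $h(y)\pm s_\pm\,dh_y(w)\geqslant0$, hence $|d\log h(w)|\leqslant2F_\C(y,w)$.
\end{proof}

\subsection{Legendre transform}\label{sec_legendre}

Let $X^*\subset V^*$ be the dual cone, $\C^*$ a bounded section of it, and $u^*=u_{\C^*}$. The map $x\mapsto d(\log u)_x$ is a diffeomorphism from $X$ to $X^*$, and at corresponding points
\[
u^*=u^{-1},\qquad G_{u^*}=G_u^{-1}.
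\]
This is the conormal duality of affine spheres \cite{Loftin}. The map induces an isometry $\Leg\colon\C\to\C^*$ of the Blaschke metrics, under which the fibre metrics on $E$ and $E^*=\Lambda^mV^*$ are dual to each other. The Hodge star therefore gives
\begin{equation}\label{eq_selfdual}
\dim\HH(\C^*)=\dim\HH(\C).
\end{equation}

For a compact set $Y\subset\dC$, let
\[
Y^\#=\{\eta\in\dC^*\mid\eta(y)=0\text{ for some }y\in Y\}
\]
be the compact set of supporting hyperplanes at points of $Y$. We use the same notation for subsets of $\dC^*$. Two distinct points of $\dC$ are joined by a segment if and only if they lie on a common supporting hyperplane. So $\St(Y):=Y^{\#\#}$ is the union of $Y$ and of all the segments which meet it.

\begin{lem}\label{lem_legendre}
Let $Y\subset\dC$ be compact, and let $O$ be a neighborhood of $Y^\#$ in $\overline{\C^*}$. Then $\Leg(y)\in O$ for all $y\in\C$ close enough to $Y$. The same holds with $\C$ and $\C^*$ exchanged.
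\end{lem}

\begin{proof}
If $\eta=\Leg(y)$, homogeneity gives $\eta(y)=u(y)u^*(\eta)$. So if $y_i\to y\in Y$, every limit point of $\Leg(y_i)$ vanishes at $y$.
\end{proof}

\section{Spectral gap outside the middle degree}\label{sec_gap}

\subsection{A Bochner identity}

Let $G=\Hess\psi$ be any Hessian Riemannian metric on $X$. We use it to measure both forms and coefficients, and we integrate against $e^{-\phi}dx$, where $\phi$ is smooth. Through $G$, a $q$-form with values in $\Lambda^pV$ is a section of $\Lambda^qTX\otimes\Lambda^pTX$. Exchanging the two factors defines an isometry $J$ onto the $p$-forms with values in $\Lambda^qV$.

The next lemma is the Bochner--Kodaira--Nakano identity of the tube over $X$; compare \cite{Shima,Akagawa}. We give a direct proof in the form that we need.

\begin{lem}\label{lem_bochner}
Suppose that $\Hess\phi=sG$ for a constant $s\in\R$. If $\alpha$ is a compactly supported smooth $q$-form with values in $\Lambda^pV$, then
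\[
\Q(\alpha)=\Q(J\alpha)+s(q-p)\|\alpha\|^2 .
\]
\end{lem}

\begin{proof}
Write the flat connection as $\nabla+\Phi$, where $\nabla$ is the Levi-Civita connection. The tensor $\Phi$ is totally symmetric, since its components in linear coordinates are $-\frac12\partial_i\partial_j\partial_k\psi$. From now on, indices refer to an orthonormal frame which is parallel at the point considered.

The skew and symmetric parts of the flatness equation show that the curvature is $R_{ij}=-[\Phi_i,\Phi_j]$ and that $\nabla\Phi$ is totally symmetric. Write $dx=e^a\,d\vol_G$. Then $\tr\Phi_i=\nabla_ia$, and so $\sum_i\nabla_i\Phi_i=\nabla^2a$.

For an endomorphism $A$ of $TX$, let $A'$ and $A''$ be the derivations it induces on the first and second factors. Thus $A'=\sum A_{ij}\epsilon_i\iota_j$, where $\epsilon_i$ and $\iota_j$ are the exterior and interior products on the first factor. Put $2f=\phi-a$. Multiplication by $e^{-f}$ brings us back to the Riemannian measure. It turns $d$ and $d^*$ into
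\[
\sum\epsilon_i(\nabla_i+B_i)\quad\text{and}\quad\sum\iota_i(-\nabla_i+B_i),\qquad B_i=\Phi_i''+\nabla_if .
\]
The Laplacian $\Delta=dd^*+d^*d$ becomes
\begin{align*}
\Delta&=\sum_i(-\nabla_i+B_i)(\nabla_i+B_i)+\sum_{i,j}\epsilon_i\iota_j\,[\nabla_i+B_i,-\nabla_j+B_j]\\
&=\nabla^*\nabla+|df|^2-\tr\nabla^2f+\sum_i(\Phi_i'')^2+(2\Phi_{\nabla f}-\nabla^2a)''+2(\nabla^2f)'\\
&\qquad+\sum_{i,j}\epsilon_i\iota_j[\Phi_i,\Phi_j]'+2\sum_{i,j}\epsilon_i\iota_j\big([\Phi_i,\Phi_j]+\nabla_i\Phi_j\big)''.
\end{align*}
The last sum commutes with $J$, because the tensors $[\Phi_i,\Phi_j]_{kl}$ and $\nabla_i\Phi_{jkl}$ are invariant under the exchange of $(i,j)$ and $(k,l)$.

For the sum before it, we use the relation $\epsilon_i\iota_j\epsilon_k\iota_l=\delta_{jk}\epsilon_i\iota_l-\epsilon_i\epsilon_k\iota_j\iota_l$ and the symmetry of $\Phi$. Summing over all indices,
\begin{align*}
\sum(\Phi_{ikb}\Phi_{jlb}-\Phi_{jkb}\Phi_{ilb})\,\epsilon_i\iota_j\epsilon_k\iota_l
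&=\sum(\Phi_b^2)'-\Phi_{\nabla a}'+\sum\Phi_{jkb}\Phi_{ilb}\,\epsilon_i\epsilon_k\iota_j\iota_l\\
&=\sum(\Phi_b')^2-\Phi_{\nabla a}' .
\end{align*}
The operators $\nabla^*\nabla$, $\sum_b\big((\Phi_b')^2+(\Phi_b'')^2\big)$ and $A'+A''$ commute with $J$. So, modulo operators which commute with $J$,
\[
\Delta\equiv\big(\nabla^2(2f+a)-\Phi_{\nabla(2f+a)}\big)'=(\Hess\phi)'.
\]
On $q$-forms this is multiplication by $sq$. Hence $\Q(\alpha)-sq\|\alpha\|^2=\Q(J\alpha)-sp\|\alpha\|^2$.
\end{proof}

\subsection{The gap for a barrier}

\begin{prop}\label{prop_gap}
For every barrier $v$, the complex of $v$ with values in $E$ has gap $j(j+1)$ in degrees $m\pm j$. In particular, it has gap $2$ in every degree $q\neq m$.
\end{prop}

\begin{proof}
Equip $X$ with $G_v$ and the measure $v^{-1}dx$, so that Lemma \ref{lem_bochner} applies with $s=-1$. By \eqref{eq_product}, the complex of $\Lambda^pV$-valued forms on $X$ is the tensor product of the complex of $v$ and of the de Rham complex of $(\R,e^{2(m-p)t}dt)$. Its Laplacian is the sum of the two Laplacians. The second one is conjugate to $-\partial_t^2+(m-p)^2$ in both degrees. So $\Lambda^pV$-valued forms on $X$ have gap $(m-p)^2$ in every degree.

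Let $\beta$ be a compactly supported $E$-valued $l$-form on $X$. Then $J\beta$ has values in $\Lambda^lV$, and Lemma \ref{lem_bochner} gives
\[
\Q(\beta)\geqslant\big((l-m)^2-(l-m)\big)\|\beta\|^2 .
\]
Now let $\alpha$ be a compactly supported $q$-form on $\C$ and let $b\in C_c^\infty(\R)$. Take $\beta=b(t)\alpha$ if $q=m-j$, and $\beta=b(t)\,dt\wedge\alpha$ if $q=m+j$. In both cases we get
\[
\|b\|^2\Q(\alpha)+\|b'\|^2\|\alpha\|^2\geqslant j(j+1)\|b\|^2\|\alpha\|^2 .
\]
The ratio $\|b'\|/\|b\|$, computed in $L^2(\R,dt)$, can be made arbitrarily small.
\end{proof}

\subsection{Weights given by a larger convex set}

Let $\C'\supset\C$ be a bounded convex open subset of $\R^n$, and let $h$ be the restriction of $u_{\C'}$ to $X$. We denote by $L_\kappa$ the complex of $E$-valued forms on $\C$ with
\[
\int_\C|\alpha|^2\,(u/h)^\kappa\,d\mu<\infty .
\]
The construction of the next section requires an exponent $\kappa>1$. This is the reason for the range in the following statement.

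\begin{prop}\label{prop_weighted}
For $0\leqslant\kappa\leqslant3/2$, the complex $L_\kappa$ is concentrated and $\dim H^m(L_\kappa)=\dim\HH(\C)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem_gradient}, the function $\theta=\frac12\log(u/h)$ has bounded $g$-gradient. Since $F_{\C'}\leqslant F_\C$, Theorem \ref{thm_CY} bounds $g_h$ by a multiple of $g$. Hence $G_h=g_h+(d\log u-2d\theta)^2$ is bounded by a multiple of $G_u$.

Let $0\leqslant\kappa\leqslant1/2$ and $v=u^{1-\kappa}h^\kappa$. Then $G_v=(1-\kappa)G_u+\kappa G_h\asymp G_u$, so $v$ is a barrier. By \eqref{eq_product},
\[
g_v\asymp g,\qquad|e|_v^2\asymp(v/u)^{2m}|e|_u^2\quad(e\in E),\qquad\mu_v=(u/v)^{2m+1}\mu .
\]
As $u/v=(u/h)^\kappa$, the complex of $v$ is $L_\kappa$ with an equivalent norm. It is concentrated by Proposition \ref{prop_gap}.

Now let $\kappa=\frac12+a$ with $0\leqslant a\leqslant1$, and take $v=\sqrt{uh}$. Up to equivalence, $L_\kappa$ is the complex of $v$ with the weight $e^{2a\theta}$. We have
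\[
G_v\geqslant\tfrac12(d\log u)^2+\tfrac12(d\log h)^2\geqslant d\theta^2 ,
\]
so $|d\theta|_{g_v}\leqslant1$. Since $a<\sqrt2$, Lemma \ref{lem_weights}(1) shows that $L_\kappa$ is concentrated. The equality of dimensions follows from Lemma \ref{lem_weights}(2).
\end{proof}

\section{Behavior at infinity of closed forms}\label{sec_infinity}

\subsection{Extension from a convex subset}

\begin{prop}\label{prop_extension}
Let $Z\subset\R^n$ be compact and convex. Let $\tau$ be a compactly supported smooth $E$-valued $m$-form on $\C$ with $Z\cap\supp d\tau=\emptyset$. Then there is a closed $E$-valued $m$-form $z$ on $\C$ such that
\[
z=\tau\ \text{ on } Z\cap\C\qquad\text{and}\qquad\int_\C|z|^2u^{3/2}d\mu<\infty .
\]
\end{prop}

\begin{proof}
By smoothing an affine function of the distance to $Z$, we find a smooth convex function $\varphi$ on $\R^n$ with $\varphi\leqslant-2$ on $Z$ and $\varphi\geqslant1$ on $\supp d\tau$. On $X$, set
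\[
\phi(e^ry)=e^r\varphi(y)-\tfrac12\log u(e^ry),\qquad G=\Hess\phi .
\]
The Hessian of the first term is $e^r(\Hess\varphi)(dy,dy)$. Therefore $\frac12G_u\leqslant G\leqslant C(1+e^r)G_u$ for some $C$, and $G$ is complete. Also $G_u\asymp g+dr^2$, by Lemma \ref{lem_gradient}.

Consider the $E$-valued forms on $(X,G,e^{-\phi}dx)$. By \eqref{eq_product}, the density $|\gamma|_G^2\,e^{-\phi}dx$ of such a form is equal to
\begin{equation}\label{eq_density}
|\gamma|^2\;e^{3r/2}\exp\big(-e^r\varphi(y)\big)\,u(y)^{3/2}\,dr\,d\mu(y),
\end{equation}
up to a factor which lies between constant multiples of $(1+e^r)^{-2N}$ and $1$. Here $|\gamma|$ is computed with $g+dr^2$ and the fibre metric $|\cdot|_u$. In particular, the pull-back of $d\tau$ to $X$ has finite norm.

By Lemma \ref{lem_bochner} with $s=1$, this complex has gap $1$ in degree $m+1$. So the pull-back of $d\tau$ is $d\gamma$ for some $m$-form $\gamma$ of finite norm. Write $\gamma=\gamma_r+dr\wedge\sigma_r$, where $\gamma_r$ and $\sigma_r$ are forms on $\C$. In the sense of distributions,
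\[
d\gamma_r=d\tau,\qquad\partial_r\gamma_r=d\sigma_r .
\]
Let $U=\C\cap\{\varphi<-1\}$. Over $U$, the weight in \eqref{eq_density} grows faster than any exponential as $r\to+\infty$. Hence
\begin{equation}\label{eq_decay}
\int_0^1\!\!\int_\C|\gamma_r|^2u^{3/2}d\mu\,dr<\infty,\qquad
\int_0^\infty\! e^r\!\int_U\big(|\gamma_r|^2+|\sigma_r|^2\big)u^{3/2}d\mu\,dr<\infty .
\end{equation}

Choose a smooth function $b$ with $b=0$ on $(-\infty,0]$ and $b=1$ on $[1,\infty)$. For $T\geqslant0$, put $\bar\gamma_T=\int b'(r-T)\gamma_r\,dr$. Then $\bar\gamma_0\in L^2(u^{3/2}\mu)$, $d\bar\gamma_0=d\tau$, and
\[
\bar\gamma_0-\bar\gamma_T=-d\int\big(b(r)-b(r-T)\big)\sigma_r\,dr .
\]
Let $T\to\infty$. By \eqref{eq_decay} and the Cauchy--Schwarz inequality, $\bar\gamma_T$ tends to $0$ in $L^2(U,u^{3/2}\mu)$, and the integral converges in that space. So $\bar\gamma_0=d\sigma$ on $U$, for some $\sigma\in L^2(U,u^{3/2}\mu)$.

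Finally, let $\zeta$ be a smooth function on $\R^n$, supported in $\{\varphi<-1\}$ and equal to $1$ near $Z$. Its gradient is bounded by Lemma \ref{lem_gradient}. The form $z=\tau-\bar\gamma_0+d(\zeta\sigma)$ has the required properties.
\end{proof}

\subsection{Square-integrable primitives}

\begin{defin}
Let $O\subset\bC$ be open. A compactly supported smooth $m$-form $\tau$ on $\C$ is \emph{exact off $O$} if there is an $(m-1)$-form $\sigma$ on $\C$, with $\sigma$ and $d\sigma$ locally square-integrable, such that $\sigma\in L^2(\C\sm O,\mu)$ and $d\sigma=\tau$ on $\C\sm O$.
\end{defin}

Note that there is no weight in this definition.

\begin{prop}\label{prop_primitive}
Let $A=B^\#$, where $B\subset\dC^*$ is compact, and let $O\subset\bC$ be an open neighborhood of $\St(A)$. There is a neighborhood $O_0\subset O$ of $A$ in $\bC$ with the following property. In the space of compactly supported smooth $E$-valued $m$-forms $\tau$ with $\supp d\tau\subset O_0$, those which are exact off $O$ form a subspace of codimension at most $\dim\HH(\C)$.
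\end{prop}

\begin{proof}
We first choose the weight. Let $K$ be a compact neighborhood of $\dC\sm O$ in $\dC$ which is disjoint from $\St(A)$. Every $\eta\in K^\#$ is then positive on $A$. Let $\C'$ be the set of points of a large open ball at which all the $\eta\in K^\#$ are positive. This set is open and convex, and contains $\C\cup A$. Put $h=u_{\C'}$.

Fix $o\in\C$. If $y\notin\C$ is close to $\dC\sm O$, then $[o,y]$ meets $\dC$ at a point of $K$, so $y\notin\C'$. By compactness, there is $\varepsilon>0$ such that $\C$ and $\C'$ coincide in the Euclidean $\varepsilon$-ball around any point of $\C\sm O$. At these points,
\[
F_{\C'}(y,w)\leqslant F_\C(y,w)\leqslant F_{\C'}(y,w)+|w|/\varepsilon ,
\]
so $F_\C\asymp F_{\C'}$. By Theorem \ref{thm_CY}, the Blaschke volumes $u^{-N}dy$ and $h^{-N}dy$ are comparable there. Thus
\begin{equation}\label{eq_uh}
u\asymp h\quad\text{on }\C\sm O .
\end{equation}

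Next, let $O_1\subset O$ be an open neighborhood of $A$ in $\bC$ whose closure lies in $\C'$. The function $h$ is bounded away from $0$ on $O_1$. Let $Z$ be the convex hull of $\bC\s m O_1$. Each point of $A$ is a zero of some $\eta\in B$. All the zeros of $\eta$ in $\bC$ belong to $A$, so $\eta$ is positive on $Z$. Hence $Z\cap A=\emptyset$, and we set $O_0=\bC\sm Z$.

To each $\tau$ with $\supp d\tau\subset O_0$, Proposition \ref{prop_extension} associates a closed form $z$. By making this choice on a basis, we may assume that $z$ depends linearly on $\tau$. The form $z$ is equal to $\tau$ outside $O_1$, and $u/h$ is at most a multiple of $u$ on $O_1$. So $z\in L_{3/2}$.

By Proposition \ref{prop_weighted}, the class of $z$ in $H^m(L_{3/2})$ vanishes for all $\tau$ in a subspace of codimension at most $\dim\HH(\C)$. For such a $\tau$, we have $z=d\sigma$ with $\sigma\in L_{3/2}$. By \eqref{eq_uh}, $\tau$ is exact off $O$.
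\end{proof}

\section{Harmonic forms in the middle degree}\label{sec_middle}

\subsection{Linked cycles}

In this section, the wedge product of an $E$-valued form and an $E^*$-valued form includes the contraction of the coefficients.

\begin{lem}\label{lem_stokes}
Let $W,W'$ be open subsets of $\bC$ with disjoint closures. Let $\tau,\tau'$ be compactly supported smooth $m$-forms on $\C$, with values in $E$ and $E^*$ respectively. Suppose that
\begin{itemize}
\item $\tau$ is exact off $W$, $\supp d\tau\subset W$ and $\supp\tau\cap\overline{W'}=\emptyset$;
\item $\tau'$ is exact off $W'$, $\supp d\tau'\subset W'$ and $\supp\tau'\cap\overline W=\emptyset$.
\end{itemize}
Then $\int_\C\tau\wedge\tau'=0$.
\end{lem}

\begin{proof}
Let $\sigma,\sigma'$ be the primitives. Let $\zeta$ be a smooth function on $\R^n$, equal to $1$ near $\overline W$ and to $0$ near $\overline{W'}$. Then $\zeta\,d\tau'=0$ and $(1-\zeta)\,d\tau=0$. Stokes' formula for the compactly supported forms $\zeta\,\sigma\wedge\tau'$ and $(1-\zeta)\,\tau\wedge\sigma'$ gives
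\[
\int\zeta\,\tau\wedge\tau'=-\int d\zeta\wedge\sigma\wedge\tau',\qquad
\int(1-\zeta)\,\tau\wedge\tau'=(-1)^m\int d\zeta\wedge\tau\wedge\sigma' .
\]
Adding these, we get
\[
\int\tau\wedge\tau'=(-1)^{m-1}\int d\Xi,\qquad\Xi=d\zeta\wedge\sigma\wedge\sigma' .
\]
The form $d\zeta$ is bounded, and both $\sigma$ and $\sigma'$ are square-integrable on its support. So $\Xi$ is integrable, while $d\Xi$ has compact support. Since $g$ is complete, there are compactly supported cut-off functions which are equal to $1$ on $\supp d\Xi$ and have arbitrarily small gradient. Hence $\int d\Xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_linking}]
Put the origin of $\R^n$ in $\C$, and give $\dC$ the smooth structure of the unit sphere by radial projection. By assumption, the compact sets $\St^2(Y)$ and $\St^2(Y')$ are disjoint. Choose open neighborhoods $S,S'$ of them in $\dC$ with disjoint closures, and set
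\[
W=\{sy\mid y\in S,\ \tfrac12<s\leqslant1\},\qquad W'=\{sy\mid y\in S',\ \tfrac12<s\leqslant1\}.
\]

Apply Proposition \ref{prop_primitive} to $A=(Y^\#)^\#$ and $O=W$. This gives a neighborhood $W_0\subset W$ of $Y$.

On the dual side, take $A'=(Y')^\#$. We have $\St(A')^\#=\St^2(Y')\subset W'$. By Lemma \ref{lem_legendre}, the set $\St(A')$ has an open neighborhood $O'$ in $\overline{\C^*}$ with $\Leg^{-1}(O')\subset W'$. Proposition \ref{prop_primitive}, applied to $\C^*$, $A'$ and $O'$, gives a neighborhood $O_0'$ of $A'$. By Lemma \ref{lem_legendre} again, $Y'$ has a neighborhood $W_0'\subset W'$ with $\Leg(W_0'\cap\C)\subset O_0'$.

Set $D=\dim\HH(\C)$. Using the isometry $\Leg$ and \eqref{eq_selfdual}, we have obtained the following:
\begin{enumerate}
\item[(a)] among the $E$-valued forms $\tau$ with $\supp d\tau\subset W_0$, those exact off $W$ have codimension at most $D$;
\item[(b)] among the $E^*$-valued forms $\tau'$ with $\supp d\tau'\subset W_0'$, those exact off $W'$ have codimension at most $D$.
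\end{enumerate}

It remains to construct such forms. If $k$ is infinite, we replace it by an arbitrary integer. Choose reduced cycles $c_1,\dots,c_k$ in $Y$ and $c_1',\dots,c_k'$ in $Y'$ with an invertible linking matrix. Let $\omega_i$ be a closed $m$-form on $\dC$ which is Poincar\'e dual to $c_i$ in a small neighborhood of $Y$, with compact support in the interior of $W_0\cap\dC$. On the sphere $\dC$, we can write $\omega_i=d\nu_i$. Define $\omega_j'=d\nu_j'$ in the same way, with support in the interior of $W_0'\cap\dC$. Up to a global sign, the linking numbers are the integrals $\int_{\dC}\nu_i\wedge\omega_j'$.

Let $\pi$ be the radial projection onto $\dC$. Let $f$ be a smooth function which vanishes near $0$ and is equal to $1$ outside $\frac14\C$. The forms
\[
\Theta_i=d(f\pi^*\nu_i),\qquad\Theta_j'=d(f\pi^*\nu_j')
\]
are smooth and closed. Outside $\frac14\bC$, they are supported in the cones over $\supp\omega_i$ and $\supp\omega_j'$, which are disjoint. By Stokes' formula, $\int_\C\Theta_i\wedge\Theta_j'=\int_{\dC}\nu_i\wedge\omega_j'$.

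Let $f_1\in C_c^\infty(\C)$ be equal to $1$ on $(1-\varepsilon)\C$. Let $\mathcal T$ be the span of the forms $f_1\Theta_i\otimes e$, $e\in E$, and let $\mathcal T'$ be the span of the forms $f_1\Theta_j'\otimes e'$, $e'\in E^*$. For $\varepsilon$ small, the differentials of these forms are supported in $W_0$ and $W_0'$ respectively. Their own supports avoid $\overline{W'}$ and $\overline W$ respectively.

The pairing $\int\tau\wedge\tau'$ on $\mathcal T\times\mathcal T'$ has rank $k\dim E$. By (a), (b) and Lemma \ref{lem_stokes}, it vanishes on a product of two subspaces of codimension at most $D$. Therefore $k\dim E\leqslant2D$.
\end{proof}

\subsection{Sets which avoid the segments}

\begin{proof}[Proof of Corollary \ref{cor_harmonic}]
(1) If $\C$ is strictly convex, Theorem \ref{thm_linking} applies to any two disjoint compact sets. Placing a pair of linked $(m-1)$-spheres in each of $k$ disjoint balls of $\dC$, we obtain any rank $k$. If $\dC$ is $C^1$, then $\C^*$ is strictly convex and we use \eqref{eq_selfdual}.

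(2) We first reduce to the case $j=m-1$. Suppose that $j<m-1$, and let $c$ be a reduced $j$-cycle in $\dC\sm Y$ which does not bound there. Since chains have compact support, Zorn's lemma gives a minimal compact set $Y_0\subset Y$ such that $c$ does not bound in $\dC\sm Y_0$. This set has at least two points, so it is the union of two proper compact subsets $Y_1$ and $Y_2$. By minimality, $c$ bounds in the complement of each of them. The Mayer--Vietoris sequence
\[
\widetilde H_{j+1}\big(\dC\sm(Y_1\cap Y_2)\big)\longrightarrow\widetilde H_j(\dC\sm Y_0)\longrightarrow\widetilde H_j(\dC\sm Y_1)\oplus\widetilde H_j(\dC\sm Y_2)
\]
shows that we may replace $(Y,j)$ by $(Y_1\cap Y_2,j+1)$.

So let $c'$ be a reduced $(m-1)$-cycle in $\dC\sm Y$ which does not bound there, and let $Y'$ be its support. As $Y$ meets no segment, it is disjoint from the compact set $\St^4(Y')$. Choose a compact polyhedral neighborhood $P$ of $Y$ which is still disjoint from $\St^4(Y')$. The cycle $c'$ does not bound in $\dC\sm P$. By Alexander duality, it links an $(m-1)$-cycle of $P$. Theorem \ref{thm_linking} now applies to $P$ and $Y'$, with $k\geqslant1$.
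\end{proof}

\section{Euler characteristic}\label{sec_euler}

Let $M=\C/\Gamma$ be a closed convex projective manifold. Each element of $\Gamma$ has a unique linear lift of determinant $\pm1$ which preserves $X$, and this lift preserves $u$. So $E$ descends to a flat bundle on $M$, together with the metrics.

The operator $d+d^*$, from even to odd $E$-valued forms on $M$, has index $\dim E\cdot\chi(M)$. By Atiyah's theorem \cite{Atiyah}, the index of an elliptic operator on $M$ is the difference of the von Neumann dimensions of the $L^2$ kernel and cokernel of its lift to $\C$. By Proposition \ref{prop_gap}, only the degree $m$ contributes. Hence
\begin{equation}\label{eq_atiyah}
(-1)^m\binom{2m+1}m\chi(M)=\int_M\rho\,d\mu,\qquad\rho=\sum_i|\alpha_i|^2,
\end{equation}
where $(\alpha_i)$ is an orthonormal basis of $\HH(\C)$. In particular, $(-1)^m\chi(M)>0$ if and only if $\HH(\C)\neq0$.

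\subsection{Relatively hyperbolic groups}

We use the following part of the structure theorem of Islam and Zimmer, in the case of a cocompact action; see also Weisman \cite{Weisman}.

\begin{thm}[Islam--Zimmer \cite{IZ}]\label{thm_IZ}
Suppose that $\Gamma$ is hyperbolic relative to a finite family of infinite subgroups. Then there is a continuous surjection from $\dC$ onto the Bowditch boundary, which sends every segment to a parabolic point.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm_euler}]
By \eqref{eq_atiyah}, we have to show that $\HH(\C)\neq0$. If $\C$ is strictly convex, this is Corollary \ref{cor_harmonic}(1). This covers the case where $\Gamma$ is Gromov-hyperbolic \cite{Benoist04}.

In general, we discard the trivial peripheral subgroups and let $\Pi$ be the map given by Theorem \ref{thm_IZ}. The Bowditch boundary is a compact metrizable space with countably many parabolic points. It has more than one point, because the peripheral subgroups are proper. Composing $\Pi$ with the distance to a point, we get a non-constant continuous function $f\colon\dC\to\R$ which takes only countably many values on the union of the segments.

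Choose $a$ strictly between $\min f$ and $\max f$, outside this countable set. The compact set $Y=f^{-1}(a)$ separates $\dC$ and meets no segment. Corollary \ref{cor_harmonic}(2), with $j=0$, gives $\HH(\C)\neq0$.
\end{proof}

\subsection{Euler characteristic and volume}

\begin{lem}\label{lem_test}
For all $m$ and $\delta$, there is $R$ with the following property. In a $\delta$-hyperbolic Hilbert geometry of dimension $2m$, every Blaschke ball $B(y,R)$ contains the support of a smooth $E$-valued $m$-form $\alpha$ with $\|\alpha\|=1$ and $\Q(\alpha)<1$.
\end{lem}

\begin{proof}
Otherwise, there are counterexamples $(\C_i,y_i)$ for radii $R_i\to\infty$. The projective group acts cocompactly on the space of pointed properly convex open sets \cite{Benzecri}, so we may assume that $(\C_i,y_i)$ converges to some $(\C,y)$. A limit of $\delta$-hyperbolic convex sets is $\delta$-hyperbolic, and is therefore strictly convex \cite{Benoist03}.

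By Corollary \ref{cor_harmonic}, $\HH(\C)\neq0$. Approximating a harmonic form, we get a compactly supported smooth form on $\C$ with $\Q(\alpha)<\|\alpha\|^2$. By the continuity in Theorem \ref{thm_CY}, the same form satisfies this inequality in $\C_i$ for $i$ large, and its support stays at a bounded distance from $y_i$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_volume}]
The non-zero spectrum of the Laplacian in degree $m$ is contained in the union of its spectra in degrees $m\pm1$. By Proposition \ref{prop_gap}, it lies in $[2,\infty)$. So a form $\alpha$ given by Lemma \ref{lem_test} has a projection onto $\HH(\C)$ of squared norm at least $1/2$. By the Cauchy--Schwarz inequality, for every $y\in\C$,
\[
\frac12\leqslant\sum_i\langle\alpha,\alpha_i\rangle^2\leqslant\int_{B(y,R)}\rho\,d\mu .
\]
We integrate in $y$ over a fundamental domain. Since $\rho$ is $\Gamma$-invariant, Fubini's theorem gives
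\[
\frac12\,\mu(M)\leqslant\int_M\rho(y)\,\mu\big(B(y,R)\big)\,d\mu(y).
\]
By \cite{Benzecri} and Theorem \ref{thm_CY}, the volume of $B(y,R)$ is bounded in terms of $n$ and $R$. The result follows from \eqref{eq_atiyah}.
\end{proof}

\end{document}
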